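\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Dt}{\widetilde{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ol}{\Omega^{\log}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}

\title[Hidden symmetries of moduli spaces of curves]{Hidden symmetries of moduli spaces of curves in positive characteristic}
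\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of any characteristic. We prove that for $g\geq 4$ the moduli stack $\M_g$ over $k$ has no nontrivial finite \'etale correspondences. In characteristic zero this is Mochizuki's algebraic form of Royden's theorem, whose proof rests on the Teichm\"uller metric. We first establish the result for tame covers of $\M_{g,n}$ with level structure, whenever $2g-2+n\geq 3$, by adapting the strategy of Kannan's computation of the symmetries of tropical moduli spaces. We then show that for $g\geq 4$ every finite \'etale cover of $\M_g$ is tame.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli stack of principally polarized abelian varieties has few automorphisms but many hidden symmetries: through the Hecke correspondences, one variety can cover it in several different ways. Over $\mathbb{C}$, the moduli stacks of curves behave in the opposite manner. Mochizuki \cite[Theorem 6.1]{Moc} deduced from the work of Royden \cite{Roy} and Earle and Kra \cite{EK} that when $2g-2+n\geq 3$, the only finite \'etale correspondences of $\M_{g,n}$ come from relabelling the marked points. In this paper we take up the same problem in positive characteristic.

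We work over an algebraically closed field $k$ of characteristic $p\geq 0$. A \textsl{cover} of $\M_{g,n}$ is a finite \'etale representable morphism $X\to\M_{g,n}$ with $X$ connected. It is \textsl{tame} if it is tamely ramified along the boundary of $\Mb_{g,n}$. It is \textsl{neat} if it is tame and the normalization of $\Mb_{g,n}$ in $X$ is a scheme. For instance, the space $\M_{g,n}[\ell]$ of curves with symplectic level $\ell$ structure is neat for $\ell\geq 3$ invertible in $k$, and so is every tame cover dominating it.

\begin{thm}\label{Main}
Let $f:X\to\M_{g,n}$ and $f':X\to\M_{g',n'}$ be covers, where $2g-2+n\geq 3$ and $2g'-2+n'\geq 3$. Assume one of the following:
\begin{enumerate}[(a)]
\item $n=n'=0$ and $g\geq 4$;
\item $f$ and $f'$ are neat;
\item $f$ and $f'$ are tame, and $p=0$ or $p>2\max(g,g')+1$.
\end{enumerate}
Then $(g,n)=(g',n')$, and $f'\cong\sigma\circ f$ for a unique permutation $\sigma\in S_n$ of the markings.
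\end{thm}

Cases (a) and (b) hold in every characteristic, including $2$, and case (a) puts no condition on the covers. Some hypothesis is needed in general, since $\M_{0,n}$ has infinitely many wild correspondences when $p>0$ (Example \ref{Wild}). We do not decide what happens for wild covers of $\M_3$, or of $\M_{g,n}$ with $g,n\geq 1$.

\subsection{Covers of $\M_{g,n}$ and their automorphisms}
Applying Theorem \ref{Main} to a cover and its composition with an automorphism of the source, we obtain the following.

\begin{cor}
In every characteristic:
\begin{enumerate}[(i)]
\item for $g\geq 4$, every automorphism of a cover of $\M_g$ is a deck transformation, and in particular $\Aut(\M_g)$ is trivial;
\item for $2g-2+n\geq 3$ and $\ell\geq 3$ invertible in $k$, we have $\Aut(\M_{g,n}[\ell])\cong\Sp_{2g}(\Z/\ell)\times S_n$.
\end{enumerate}
\end{cor}

Case (a) of Theorem \ref{Main} is reduced to case (b) by our second result.

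\begin{thm}\label{Tame}
For $g\geq 4$, every cover of $\M_g$ is tame.
\end{thm}

By the specialization theorem for tame covers \cite[XIII]{SGA1}, the full \'etale fundamental group of $\M_g$ over $k$ is therefore a quotient of the profinite mapping class group when $g \geq 4$.

\subsection{Earlier work}
Over $\mathbb{C}$, a correspondence lifts to a biholomorphism of Teichm\"uller space, and Royden's theorem identifies it by studying the Teichm\"uller metric. The result does not specialize to characteristic $p$. Each of two tame maps $X\to\M_{g,n}$ gives a lift of $X$ to characteristic zero, but nothing says in advance that the two lifts agree.

The existing algebraic results concern automorphisms of the compactification. Bruno and Mella \cite{BM} and Massarenti \cite{Mas} showed that $\Aut(\Mb_{g,n})\cong S_n$ in characteristic zero when $2g-2+n\geq 3$. Fantechi and Massarenti \cite{FM} extended this to every characteristic for $g=0$, and to odd characteristic in general. These arguments classify the fibrations of $\Mb_{g,n}$, and no such classification is available for its finite covers. We know of no earlier result on correspondences of $\M_{g,n}$ in positive characteristic.

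\subsection{Connection with tropical moduli spaces}
Our plan comes from Kannan's proof \cite{Kan} that the tropical moduli space $\Delta_{g,n}$, the dual complex of the boundary of $\Mb_{g,n}$, has automorphism group $S_n$. Kannan first shows that bridges can be told apart from other edges. He then reconstructs an edge-labelled stable graph from its contractions by means of an \textsl{intersection matrix}. It follows that a symmetry is determined by its restriction to a small subcomplex, where it can be calculated.

A correspondence does not act on $\Delta_{g,n}$ a priori, so Kannan's theorem does not apply to it. However, at each deepest boundary point of a neat cover, the off-diagonal part of his intersection matrix can be read off, up to rescaling, from degrees of conormal bundles. This makes the nonseparating part of the boundary intrinsic. We then show that a correspondence is reconstructed from its restriction to that part. Restriction lowers the genus by one, and we are left with a calculation in genus zero.

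\subsection{Outline of the paper}
Section \ref{Background} collects facts on $\Mb_{g,n}$ and its neat covers. In Section \ref{First} we show that two neat covers with source $X$ define the same compactification $\Xb$, with the same nonseparating boundary components. Section \ref{Reconstruction} contains the reconstruction step.

\begin{thm}\label{Restrict}
Let $f,f':X\to\M_{g,n}$ be neat covers, with $g\geq 1$ and $2g-2+n\geq 3$. Suppose that for every nonseparating boundary component $D\subset\Xb$, the two maps have the same ramification index along $D$, and the two stable curves over the geometric generic point of $D$ are isomorphic after a permutation of the markings. Then $f'\cong\sigma\circ f$ for some $\sigma\in S_n$.
\end{thm}

The genus zero calculation is made in Section \ref{Zero}.

\begin{thm}\label{GenusZero}
If $n\geq 5$ and $f,f':X\to\M_{0,n}$ are tame covers, then $f'=\sigma\circ f$ for some $\sigma\in S_n$.
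\end{thm}

Theorem \ref{Tame} is proved in Section \ref{Tameness}, independently of Sections \ref{First}--\ref{Zero}. We deduce Theorem \ref{Main} from these three results at the start of Section \ref{Reconstruction}.

\section{The boundary of $\Mb_{g,n}$ and neat covers}\label{Background}

\subsection{Standard facts}
We write $\Ol$ for the sheaf of one-forms with logarithmic poles along the boundary. The divisor of curves with a nonseparating node is $\delta_0$, and $\lambda$, $\psi_i$, $\kappa_1$ are the usual tautological classes. The following hold in all characteristics.

\begin{enumerate}
\item[(F1)] The class $c_1(\Ol)=\kappa_1+\lambda$ on $\Mb_{g,n}$ is ample, since $\kappa_1$ is ample \cite{Cor} and $\lambda$ is semiample \cite[V.2]{FC}.
\item[(F2)] The bundle $\Ol$ is nef. On $\Mb_g$ it is the pushforward of the square of the relative dualizing sheaf, which is nef by \cite[Theorem 4.3]{Kol}. On $\Mb_{1,1}$ it is $2\lambda$. The general case follows from the nefness of $\psi_{n+1}$ \cite{Keel} and the exact sequence
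\begin{equation}\label{Forget}
0\to\pi^*\Ol_{\Mb_{g,n}}\to\Ol_{\Mb_{g,n+1}}\to\psi_{n+1}\to 0
\end{equation}
of the forgetful map $\pi$.
\item[(F3)] The branch of the boundary along which a node persists has conormal class $\psi_a+\psi_b$, where $a,b$ are the two preimages of the node.
\item[(F4)] If $2g-2+n\geq 3$, the geometric generic curve of $\M_{g,n}$ has no nontrivial automorphism, even if the markings may be permuted.
\end{enumerate}

\begin{lem}\label{Extend}
Let $u,u':Y\to\Mb_{g,n}$ be morphisms from a normal connected stack. If there is exactly one isomorphism between the two curves over a geometric generic point of $Y$, then it extends to an isomorphism $u\cong u'$.
\end{lem}
\begin{proof}
The morphism $\mathrm{Isom}(u,u')\to Y$ is finite and unramified. The closure of its generic fibre is finite and birational over $Y$, hence is a section.
\end{proof}

\subsection{Neat covers}\label{Neat}
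Let $f:X\to\M_{g,n}$ be neat. The normalization $\Xb$ of $\Mb_{g,n}$ in $X$ is a projective variety, and we also write $f$ for the map $\Xb\to\Mb_{g,n}$. By Abhyankar's lemma, this map is \'etale locally the product of an affine space with
\[\Spec k[P\cap\Q_{\geq 0}^r]\to\Spec k[\Z_{\geq 0}^r],\]
where $P\subset\Q^r$ is a lattice containing $\Z^r$ with index invertible in $k$. We use the following consequences.
\begin{itemize}
\item $\Xb$ is $\Q$-factorial, and $f^*\Ol$ is the reflexive sheaf $\Ol_{\Xb}$ of logarithmic forms on $\Xb$.
\item The local branches of the boundary $\Xb\smallsetminus X$ at a point $x$ correspond to the nodes of the curve $f(x)$. We stratify $\Xb$ by the number of branches.
\item If $D$ is a boundary component, its normalization $\Dt$ maps onto the normalization of a boundary divisor of $\Mb_{g,n}$, and this map again has the local form above.
\end{itemize}
Points of $\Dt$ are points of $D$ with a chosen branch. The conormal bundles of Cartier multiples of the branches define a class $N_D^\vee\in\operatorname{Pic}(\Dt)_\Q$, which depends only on $\Xb$ and $D$. If $r_D$ is the ramification index of $f$ along $D$, then (F3) gives
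\begin{equation}\label{Conormal}
r_DN_D^\vee=f^*(\psi_a+\psi_b).
\end{equation}

The level covers $\M_{g,n}[\ell]$ are tame because their local monodromy is unipotent. For $\ell\geq 3$ they are neat; see \cite[\S3]{Del} and \cite[2.24]{dJ}. In genus zero every tame cover is neat.

\begin{exmp}\label{Wild}
We use a construction of Kedlaya \cite{Ked} and Achinger \cite{Ach} to produce wild correspondences. Let $p>0$ and $d=n-3\geq 1$. Then $\M_{0,n}=\Spec k[x_1,\dots,x_d,w]/(wu-1)$, where $u=\prod_i x_i(x_i-1)\prod_{i<j}(x_i-x_j)$. Put $y_i=x_i+w^{p^i}$. The map $y:\M_{0,n}\to\mathbb{A}^d$ is \'etale since $dy_i=dx_i$. It is finite since $w\,u(y_1-w^p,\dots,y_d-w^{p^d})-1$ has leading coefficient $\pm1$ as a polynomial in $w$. For $a\in k^d$, the loci $\{y(x)=y(x')+a\}$ are pairwise disjoint, nonempty, finite \'etale correspondences of $\M_{0,n}$.
\end{exmp}

\section{First properties of correspondences}\label{First}

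In this section $f:X\to\M_{g,n}$ and $f':X\to\M_{g',n'}$ are neat covers, with $2g-2+n\geq 3$ and $2g'-2+n'\geq 3$. Objects attached to $f'$ carry a prime.

\begin{prop}\label{Compactification}
The identity of $X$ extends to an isomorphism $\Xb\cong\Xb'$.
\end{prop}
\begin{proof}
Put $K=\det\Ol_{\Xb}$ and $K'=\det\Ol_{\Xb'}$. The rational map $\Xb'\dashrightarrow\Xb$ is defined outside a set of codimension two, and the preimage of the boundary lies in the boundary. It therefore pulls logarithmic forms back to logarithmic forms. Hence $H^0(\Xb,mK)\subseteq H^0(\Xb',mK')$, as spaces of pluricanonical forms on $X$. By symmetry these spaces are equal for all $m$. Both $K$ and $K'$ are ample by (F1), so we conclude by taking Proj.
\end{proof}

From now on we identify $\Xb$ with $\Xb'$. The strata, the sheaf $\Ol_{\Xb}$, its determinant $K$, and the classes $N_D^\vee$ are then the same for $f$ and $f'$.

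\subsection{The intersection matrix}
For a boundary component $D$ and the closure $R$ of a one-dimensional stratum of $\Dt$, set
\[\nu(R)=\frac{N_D^\vee\cdot R}{K\cdot R}.\]
Along $R$, exactly one component of the normalized stable curve has varying moduli. We call it the \textsl{moving component}. Its moduli space is $\Mb_{0,4}$ or $\Mb_{1,1}$. By adjunction, $K$ restricts to the log canonical class of that space, which has degree $1$ or $1/12$ respectively. A $\psi$ class has degree $1$ or $1/24$ respectively. Suppose that $s$ of the two points $a,b$ lie on the moving component. Then (\ref{Conormal}) gives
\begin{equation}\label{Nu}
r_D\,\nu(R)=\begin{cases} s&\text{if the moving component has type }(0,4),\\ s/2&\text{if it has type }(1,1).\end{cases}
\end{equation}

\begin{defn}
Let $x\in\Xb$ be a zero-dimensional stratum, and number the branches through $x$. For $i\neq j$, put $\nu_{ij}=\nu(R)$, where $R$ is the one-dimensional stratum inside the $j$th branch which lies on all branches except the $i$th.
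\end{defn}

The numbering labels the edges of the trivalent dual graph of $f(x)$. Following \cite[\S4]{Kan}, let $\langle i,j\rangle$ be the number of vertices common to the edges $i$ and $j$. Thus $\langle i,i\rangle$ is $1$ for a loop and $2$ otherwise. Formula (\ref{Nu}) becomes
\begin{equation}\label{Matrix}
\nu_{ij}=\frac{\langle i,i\rangle}{r_j\langle j,j\rangle}\,\langle i,j\rangle .
\end{equation}
The left side is the same for $f$ and $f'$. In particular, two labelled edges meet in the dual graph of $f(x)$ if and only if they meet in that of $f'(x)$.

\subsection{Types of boundary components}
With respect to $f$, we call a boundary component $D$ \textsl{nonseparating} if it lies over $\delta_0$. We call it a \textsl{tail} if its node cuts off a rational component with two markings, and \textsl{split} otherwise. The use of adjacency to detect split components below is familiar from the study of curve complexes \cite{Iva}.

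\begin{prop}\label{Types}
Each boundary component $D$ has the same type for $f$ as for $f'$. In particular $g=0$ if and only if $g'=0$. In that case $r_D=r_D'$ for every $D$.
\end{prop}
\begin{proof}
Choose a zero-dimensional stratum on $D$, with $D$ as its $j$th branch. Form the graph on the indices $i\neq j$ in which $i$ and $i'$ are joined when $\nu_{ii'}\neq 0$. By (\ref{Matrix}), it is disconnected exactly when edge $j$ is a bridge with further edges on both sides. This says that $D$ is split.

Suppose that $D$ is a tail. One of $a,b$ lies on a component without moduli, so $s\leq 1$ in (\ref{Nu}). A moving component of type $(1,1)$ with $s=1$ would force $(g,n)=(1,2)$, which is excluded. So $\nu$ takes only one nonzero value on $\Dt$.

Suppose that $D$ is nonseparating. As $2g-2+n\geq 3$, the space $\Mb_{g-1,n+2}$ has a two-dimensional stratum of curves with a five-pointed rational component carrying $a$ and $b$. On the boundary curves of this stratum, $s$ takes both values $1$ and $2$. So $\nu$ takes at least two nonzero values on $\Dt$. The three types are thus distinguished without reference to $f$.

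In genus zero, the only nonzero value of $\nu$ on $\Dt$ is $1/r_D$, and this value is attained.
\end{proof}

\section{Reconstruction from the nonseparating boundary}\label{Reconstruction}

We first explain how the main theorem follows from the three results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{Main}]
Uniqueness of $\sigma$ follows from (F4). By (F4) and Lemma \ref{Extend}, we may replace $X$ by a connected finite \'etale cover. In cases (a) and (c) we pass to a Galois cover trivializing the $\ell$-torsion of both Jacobians, for a prime $\ell\geq 3$ different from $p$. In case (a), both maps are then neat by Theorem \ref{Tame}. In case (c) with $p>0$, we take $\ell$ to be a primitive root modulo $p$. Then $\Sp_{2g}(\Z/\ell)\times\Sp_{2g'}(\Z/\ell)$ has order prime to $p$, so both maps remain tame and become neat. For $p=0$ tameness is automatic. It therefore suffices to treat case (b).

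We use induction on $g$. If $g=0$, then $g'=0$ by Proposition \ref{Types}, so $n=n'$ and Theorem \ref{GenusZero} applies. Let $g\geq 1$, and let $D$ be a nonseparating component. Pass to a connected \'etale cover of $\Dt$ on which the preimages of the node are ordered, for both $f$ and $f'$. By \S\ref{Neat}, its open stratum is a neat cover of both $\M_{g-1,n+2}$ and $\M_{g'-1,n'+2}$. By induction $(g,n)=(g',n')$, and the two maps to $\Mb_{g-1,n+2}$ agree after a permutation of the $n+2$ points.

Under this identification, let $\{a,b\}$ and $\{a',b'\}$ be the pairs of points glued by $f$ and $f'$. By (\ref{Conormal}),
\[(\psi_a+\psi_b)/r_D\equiv(\psi_{a'}+\psi_{b'})/r'_D\]
numerically on $\Mb_{g-1,n+2}$. Suppose that $a'\notin\{a,b\}$. Since $2g-2+n\geq 3$, there is a one-dimensional stratum whose moving component carries $a'$, while $a$ and $b$ lie on a three-pointed rational component. The left side has degree zero on it and the right side has positive degree, which is absurd. The same applies to $b'$. Hence $\{a,b\}=\{a',b'\}$, and so $r_D=r_D'$. The hypotheses of Theorem \ref{Restrict} are satisfied, and the induction is complete.
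\end{proof}

The rest of this section proves Theorem \ref{Restrict}. We measure the order to which $f$ and $f'$ agree along the nonseparating boundary, and show that it cannot be finite.

\subsection{The order of agreement}
Let $Z\subset\Xb$ be the union of the nonseparating components. For each component $D$ of $Z$, the permutation $\sigma_D$ and the isomorphism in the hypothesis are unique, by (F4) for $\M_{g-1,n+2}$. By Lemma \ref{Extend} we get an isomorphism $\theta_D:\sigma_D\circ f\cong f'$ over $\Dt$. It preserves the node belonging to the chosen branch.

Call $x\in Z$ \textsl{good} if $f(x)$ has at most two nodes and the following holds: if it has two nonseparating nodes, then it has no nontrivial automorphism fixing both, even when the markings may be permuted.

\begin{lem}\label{Good}
The points which are not good have codimension at least two in $Z$. If two branches $D_1,D_2$ of $Z$ pass through a good point $x$, then $\sigma_{D_1}=\sigma_{D_2}$, and $\theta_{D_1}=\theta_{D_2}$ at $x$. Every component of $Z$ contains such a point.
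\end{lem}
\begin{proof}
Consider a generic curve with two nodes, both nonseparating. If it is irreducible, it has no automorphisms by (F4). Otherwise it has two components meeting at both nodes. At least one of them has moduli, so they cannot be exchanged. A generic stable pointed curve has no nontrivial automorphism that fixes two markings and permutes the rest. This is clear in types $(0,3)$, $(0,4)$ and $(1,2)$, and is (F4) otherwise. The first assertion follows.

Each of $\theta_{D_1}$ and $\theta_{D_2}$ matches one node of $f(x)$ with the node of $f'(x)$ on the same branch, and hence matches both. They therefore agree at a good point. Finally, curves with two nonseparating nodes exist in $\Mb_{g,n}$, and each component of $Z$ surjects onto $\delta_0$.
\end{proof}

Let $x$ be a good point. In the following local construction we relabel the markings so that the permutation at $x$ is trivial. Choose an \'etale chart $V\to\Mb_{g,n}$ at $f(x)$, with an equation $t_e$ for the branch of each node $e$. On an \'etale neighbourhood of $x$, choose lifts $u,u'$ of $f,f'$ to $V$ which agree at $x$ and induce the isomorphism $\theta$ there. The equalizer of $u$ and $u'$ is open in $\mathrm{Isom}(f,f')$. So, by Lemma \ref{Good}, $u=u'$ on every branch of $Z$ near $x$.Each ratio $\eta_e=u'^*t_e/u^*t_e$ is a unit. For a nonseparating node this holds because $r_D=r'_D$. For a separating node, the two functions vanish only on the branch of $e$, so $\eta_e$ or $\eta_e^{-1}$ is regular, and it equals $1$ on $Z$.

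Let $I$ be the ideal generated by the elements $\eta_e-1$ and $u'^*h-u^*h$, for $h\in\cO_V$. It is the pullback of the ideal of the logarithmic diagonal, and there is a surjection
\begin{equation}\label{Rho}
\rho:\Ol_{\Xb}\to I/I^2,\qquad dh\mapsto u'^*h-u^*h,\qquad d\log t_e\mapsto\eta_e-1 .
\end{equation}
Near $Z$, neither $I$ nor $\rho$ depends on the choices made.

\begin{lem}
The ideal $I$ vanishes on $Z$.
\end{lem}
\begin{proof}
It remains to see that $\eta_e=1$ on the branch $D$ of a nonseparating node $e$. The restriction of $\eta_e$ to $\Dt$ is independent of the choice of $t_e$, since $u=u'$ there. It is therefore a regular function outside codimension two on the normal projective variety $\Dt$, so it is constant. Evaluate it at a good point on a second branch of $Z$. On that branch $u=u'$ and $u^*t_e$ is not identically zero, so $\eta_e=1$.
\end{proof}

For a component $D$ of $Z$, put $m_D=\operatorname{ord}_D(I)/r_D>0$. If some $m_D$ is infinite, then $u=u'$ near the generic point of $D$. Theorem \ref{Restrict} then follows from (F4) and Lemma \ref{Extend}. So we assume that every $m_D$ is finite, and seek a contradiction.

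Let $m$ be the least of the $m_D$, and fix a component $D$ attaining it. Choose $N>0$ with $mN\in\Z$. If $q$ is a local equation of $f^*\delta_0$ at a good point, normality gives
\begin{equation}\label{Divisible}
I^N\subseteq(q^{mN}),
\end{equation}
with equality at the generic point of $D$.

\subsection{The case $g\geq 2$}
We need one intersection number.

\begin{lem}\label{Square}
For $g\geq 2$ we have $\displaystyle\int_{\Mb_{g,1}}\delta_0^2\,\psi_1^{3g-4}=\frac{1}{6\cdot 24^{g-2}(g-2)!}$.
\end{lem}
\begin{proof}
The number is independent of the characteristic, as $\Mb_{g,1}$ is smooth and proper over $\Z$. The gluing map from $\Mb_{g-1,3}$ has degree two onto $\delta_0$. It pulls $\delta_0$ back to $\delta_0-\psi_a-\psi_b$ plus the divisors separating $a$ from $b$. On the latter divisors, the component not carrying the first marking has moduli, so $\psi_1^{3g-4}$ vanishes. In Witten's notation the integral is therefore
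\[\tfrac14\langle\tau_0^4\tau_{3g-4}\rangle_{g-2}-\langle\tau_0\tau_1\tau_{3g-4}\rangle_{g-1}.\]
Use the string and dilaton equations, together with $\langle\tau_{3h-2}\rangle_h=1/(24^hh!)$ \cite{FP} and $\langle\tau_0^3\rangle_0=1$. The two terms are $\frac14$ and $\frac1{12}$ times $1/(24^{g-2}(g-2)!)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Restrict} for $g\geq 2$]
By (\ref{Rho}) and (\ref{Divisible}), we obtain a nonzero map
\[\Sym^N\Ol_{\Xb}|_{\Dt}\to f^*\cO(-mN\delta_0)|_{\Dt}\]
at the good points. It extends to all of $\Dt$ by normality. Generically it is the $N$th power of a rank one quotient of $\Ol_{\Xb}|_{\Dt}$.

Let $\gamma\subset\Dt$ be an irreducible curve not contained in a certain proper closed subset. On its normalization we get a line bundle quotient $Q$ of $\Ol_{\Xb}$, and a nonzero map $Q^{N}\to f^*\cO(-mN\delta_0)$. By (F2), $\deg Q\geq 0$, so $f^*\delta_0\cdot\gamma\leq 0$.

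Now $\delta_0$ is pulled back from $\Mb_g$, and $\Dt$ surjects onto $\delta_0\subset\Mb_g$. Lifting curves to $\Dt$, we see that $\delta_0$ has nonpositive degree on every curve in $\delta_0\subset\Mb_g$ that is not contained in some fixed proper closed subset. The same follows on $\Mb_{g,1}$ by projection. Apply this to general complete intersection curves for the ample classes $\psi_1+\epsilon\kappa_1$, and let $\epsilon\to 0$. We get $\delta_0^2\psi_1^{3g-4}\leq 0$, contrary to Lemma \ref{Square}.
\end{proof}

\subsection{The case $g=1$}
Here $\delta_0^2=0$, and we look at the leading term of $\rho$ more closely.

\begin{proof}[Proof of Theorem \ref{Restrict} for $g=1$]
We may take $q=1/j$, a single equation for $f^*\delta_0$ on a neighbourhood of $Z$. Normalize this neighbourhood in an $N$th root of $q$. Let $D^+$ be the normalization of any component of the preimage of $Z$. By (\ref{Divisible}), $\rho/q^m$ restricts to a linear form
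\[\xi_{D^+}:\Ol_{\Xb}|_{D^+}\to\cO_{D^+},\]
again extended over codimension two by normality. It is nonzero if $D^+$ lies over $D$.

After an \'etale cover ordering $a$ and $b$, the variety $D^+$ is finite over $\Mb_{0,n+2}$. The residue along the branch is a surjection $\Ol_{\Xb}|_{D^+}\to\cO_{D^+}$, whose kernel is the pullback of $\Ol_{\Mb_{0,n+2}}$. This kernel is generically spanned by the pullbacks of $\Ol_{\Mb_{0,4}}=\cO(1)$ under the cross-ratio maps. These maps are nonconstant, so none of the pullbacks admits a nonzero map to $\cO_{D^+}$. Hence $\xi_{D^+}$ is a constant multiple of the residue.

Take a good point at which the branch $D$, with node $e$, meets a second branch of $Z$. Consider the regular function $(\eta_e-1)/q^m$ at a point above it. On a branch over $D$, it is a nonzero constant, since $d\log t_e$ has nonzero residue there. On a branch over the second one, it vanishes, since $d\log t_e$ has no residue there. This is a contradiction.
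\end{proof}

\section{Calculations in genus zero}\label{Zero}

We now prove Theorem \ref{GenusZero}. Write $D_{ij}\subset\Mb_{0,n}$ for the divisor on which the points $i$ and $j$ collide, and $\pi_i$ for the map forgetting the point $i$. By Proposition \ref{Types},
\begin{equation}\label{Tails}
f^*\sum_{i<j}D_{ij}=f'^*\sum_{i<j}D_{ij}.
\end{equation}

Fix a marking $b$. Let $\Phi$ be a component of a general fibre of $\pi_b\circ f'$. It is a smooth curve, covering the fibre $\PP^1$ of $\pi_b$ with some degree $e$. It meets the boundary only in the open strata of tail components. We will show that $\Phi$ is contracted by $\pi_a\circ f$ for some $a$. Put
\[w_{ij}=\tfrac1e\,f^*D_{ij}\cdot\Phi\geq 0 .\]
These numbers do not depend on the general choice of $\Phi$, and (\ref{Tails}) gives $\sum_{i<j}w_{ij}=n-1$.

For a set $J$ of four markings, let $x_J:\Xb\to\Mb_{0,4}$ be the composition of $f$ with the cross-ratio map, and put $d_J=\frac1e\deg(x_J|_\Phi)$. Counting preimages of a boundary point of $\Mb_{0,4}$, we find
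\begin{equation}\label{Splitting}
d_J=w_{ij}+w_{kl}\qquad\text{whenever }J=\{i,j,k,l\}.
\end{equation}

\begin{lem}\label{Gap}
For each $J$, either $d_J=0$ or $d_J\geq 1$.
\end{lem}
\begin{proof}
The line bundle $L=x_J^*\Ol_{\Mb_{0,4}}$ has degree $ed_J$ on $\Phi$, and it injects into $\Ol_{\Xb}$. Consider the composition
\[\alpha:L\to\Ol_{\Xb}\to f'^*\psi_b,\]
where the second map comes from (\ref{Forget}) for $\pi_b$. The kernel of the second map is trivial on $\Phi$. So if $\alpha=0$, then $L|_\Phi$ injects into a trivial bundle, and $d_J=0$.

Otherwise let $T$ be the divisor of zeros of $\alpha$. As $\psi_b$ has degree $n-3$ on a fibre of $\pi_b$,
\[\tfrac1e\,T\cdot\Phi=n-3-d_J .\]
Let $D$ be a boundary component meeting $\Phi$, with $f(D)=D_{ij}$ and $\{i,j\}\not\subset J$. We claim that the multiplicity $\mu$ of $D$ in $T$ is at least $r_D$.

Since $f'(D)=D_{bc}$ for some $c$, the class $f'^*\psi_b$ is trivial on $D$. The conormal class of $D_{ij}\cong\Mb_{0,n-1}$ is the $\psi$ class at the node, which defines a birational morphism to $\PP^{n-4}$ \cite{Kap}. Let $\gamma\subset D$ be a curve mapping with degree $e_0$ onto a general line of $\PP^{n-4}$. Then $r_DD\cdot\gamma=-e_0$. The cross-ratio of $J$ is nonconstant on $D_{ij}$, and so on the general line; thus $L\cdot\gamma\geq e_0$. Since $\gamma$ is not contained in $T-\mu D$,
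\[0\leq(T-\mu D)\cdot\gamma\leq-e_0+\mu e_0/r_D,\]
which proves the claim.

Summing over all such $D$ and using (\ref{Splitting}), we get
\[n-3-d_J\geq\sum_{\{i,j\}\not\subset J}w_{ij}=n-1-3d_J .\]
Hence $d_J\geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GenusZero}]
By (\ref{Splitting}), the average of $d_J$ over all $J$ is $4/n<1$. By Lemma \ref{Gap}, some $d_{J_0}$ is zero, so $w_{ij}=0$ for $i,j\in J_0$. For $a\notin J_0$, apply (\ref{Splitting}) to $a$ together with three elements of $J_0$. It shows that $w_{ai}$ has the same value $w_a$ for all $i\in J_0$, and that $w_a$ is one of the $d_J$. So $w_a=0$ or $w_a\geq 1$.

For distinct $a,a'\notin J_0$, the same relation gives $w_{aa'}=w_a+w_{a'}$. Now $\sum w_{ij}=n-1$ becomes $\sum_aw_a=1$. Thus exactly one $w_a$ is nonzero, and every cross-ratio not involving $a$ is constant on $\Phi$.

It follows that $\pi_a\circ f$ and $\pi_b\circ f'$ have the same components of general fibres. Distinct markings $b$ give distinct fibrations, so $b\mapsto a$ is a permutation. After relabelling, we may assume that it is the identity. A tail component lies over $D_{bc}$ exactly when it meets the general fibres for both $b$ and $c$. Together with (\ref{Tails}), this gives $f^*D_{bc}=f'^*D_{bc}$ for all $b,c$.

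Take $b=n$, and normalize the first three markings to $0,1,\infty$. Then $f$ and $f'$ restrict to two rational functions on $\Phi$. They have the same divisor and take the value $1$ at the same points, so they are equal. Their values at the points over $D_{cn}$ are the positions of the marking $c$, so these positions agree as well. Hence $f=f'$ on the general curve $\Phi$, and therefore everywhere.
\end{proof}

\section{Tameness of covers of $\M_g$}\label{Tameness}

In this section $p>0$, $g\geq 4$ and $h=g-1$. We cut $\Mb_g$ down to a threefold in mixed characteristic whose boundary can be contracted to finitely many points. Near such a point, a local Lefschetz theorem lifts any cover to characteristic zero, and this forces tameness.

\subsection{A generic threefold}
Let $W$ be the ring of Witt vectors of $k$, and fix a prime $\ell\geq 3$ different from $p$. Let $\mathcal{Y}$ be the normalization of $\Mb_{g,W}$ in $\M_{g,W}[\ell]$. It is projective over $W$, and has the local form of \S\ref{Neat} relative to $W$.

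Embed the minimal compactification of the coarse moduli space of principally polarized abelian varieties in some $\PP^r_W$ \cite[V.2.3]{FC}. The Torelli map gives $\tau:\Mb_{g,W}\to\PP^r_W$, with $\tau^*\cO(1)$ a positive multiple of $\lambda$. The image of a stable curve records exactly the components of positive genus of its normalization.

Let $\Lambda$ be the local ring of the space of $(3g-6)$-tuples of hyperplanes in $\PP^r_W$, at the generic point of its special fibre. It is an excellent discrete valuation ring with uniformizer $p$. Let $\cT\subset\mathcal{Y}_\Lambda$ be the preimage of the intersection of the $3g-6$ generic hyperplanes, and let $\cT^\circ$ be its locus of smooth curves.

The scheme $\cT$ is a localization of a fibre product of projective bundles over $\mathcal{Y}$. It is therefore normal, and it is projective and flat over $\Lambda$ of relative dimension three. Both $\cT^\circ$ and its special fibre are regular. Every boundary divisor of $\Mb_g$ has image of dimension at least $3g-6$ under $\tau$. So the generic point of each boundary component of $\mathcal{Y}_k$ lies in the image of $\cT$.

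Write $\delta_i$, for $i\geq 1$, for the divisor of curves with a separating node of genus $i$. Let $E$ be the pullback to $\cT$ of
\[5\delta_0+12\delta_1+\sum_{i\geq 2}\delta_i .\]
Theorem \ref{Tame} follows from the next two propositions.

\begin{prop}\label{Ample}
The line bundle $\cO(-E)|_E$ is ample.
\end{prop}

\begin{prop}\label{Lefschetz}
Let $(R,\mathfrak m)$ be a complete normal local domain of dimension four, with $0\neq p\in\mathfrak m$. Suppose that $U_0=\Spec(R/p)\smallsetminus\{\mathfrak m\}$ is regular. Then every finite \'etale cover of $U_0$ extends to an open neighbourhood of $U_0$ in $\Spec R$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{Tame}]
The level cover is tame. So it suffices to show that every finite \'etale cover $X$ of $\M_{g,k}[\ell]$ is tame along the boundary of $\mathcal{Y}_k$.

We use Artin's contraction theorem \cite[Corollary 6.10]{Art}: a proper Cartier divisor with ample conormal bundle, in a scheme of finite type over an excellent Dedekind ring, can be contracted onto the base. Artin's lifting condition is automatic here, since functions on the base extend to all thickenings. Proposition \ref{Ample} and Stein factorization thus give a proper birational map $\cT\to\mathcal{Z}$ to a normal algebraic space. It is an isomorphism over $\cT^\circ$, and $\mathcal{Z}\smallsetminus\cT^\circ$ is finite over $\Lambda$.

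Let $R$ be the completed local ring of an \'etale chart of $\mathcal{Z}$ at a closed point outside $\cT^\circ$. Let $V\subset\Spec R$ be the preimage of $\cT^\circ$. By excellence, $R$ is normal of dimension four, $V$ is regular, and the special fibre of $V$ is the regular scheme $U_0$.

By Proposition \ref{Lefschetz}, the pullback of $X$ to $U_0$ extends to an open neighbourhood of $U_0$. The complement of this neighbourhood meets $\{p=0\}$ only in $\mathfrak m$, so it has dimension at most one. By purity of the branch locus, the cover extends to a finite \'etale cover of $V$.

Now $V$ is the complement of the boundary in $\cT\times_{\mathcal{Z}}\Spec R$. Take the generic point of a boundary component of the special fibre. The local ring there is regular, with parameters $p$ and $t$, where $t$ defines the boundary. Our cover is \'etale where $t\neq 0$. It is tame along $t=0$, whose generic point has characteristic zero. By Abhyankar's lemma \cite[XIII.5.2]{SGA1}, it becomes \'etale after adjoining a root of $t$ of order prime to $p$. Hence its special fibre is tame.

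The maps from $\cT\times_{\mathcal{Z}}\Spec R$ to $\cT$ and to $\mathcal{Y}$ are regular morphisms, so tameness descends along them. As $R$ varies, we reach every boundary component of $\mathcal{Y}_k$.
\end{proof}

\subsection{Proof of Proposition \ref{Ample}}
We begin with a bound on the degrees of points on the generic curve.

\begin{lem}\label{Degree}
Let $F$ be a finitely generated, purely transcendental extension of the function field of $\M_h$, and let $C_F$ be the generic curve over $F$. The separable degree $d$ of any closed point of $C_F$ is divisible by $h-1$.
\end{lem}
\begin{proof}
Put $G=\Z/(h-1)$. An ordinary curve of genus two has a connected \'etale $G$-cover $C_0$, which has genus $h$. Then $G$ acts on $\M_h[\ell]$ and on its universal curve, fixing a point whose fibre is $C_0$ with its free $G$-action.

The sum of the $d$ distinct conjugates of our point is a point of $\Sym^dC_F$ defined over $F^{1/p^s}$, for some $s$. It gives a $G$-equivariant rational section of the relative symmetric power over a Frobenius twist of $\M_h[\ell]\times\mathbb{A}^c$, where $G$ acts trivially on $\mathbb{A}^c$. This base is smooth, and has a $G$-fixed point over $[C_0]$.

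We now use the going-down argument of Koll\'ar and Szab\'o \cite{KS}. Blow up the fixed point. By properness, the section is defined at the generic point of the exceptional divisor, so we get an equivariant rational map from this divisor to $\Sym^dC_0$. The divisor is a projective space, on which the cyclic group $G$ again has a fixed point. Repeating the procedure until the dimension is zero, we find a $G$-invariant effective divisor of degree $d$ on $C_0$. Since the action is free, $h-1$ divides $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ample}]
It suffices to check ampleness on each component of the special fibre of $E$, and we may do so after finite surjective base change. The generic linear space misses the loci of dimension less than $3g-6$ in the image of $\tau$. So for a singular curve in $\cT$, the positive genera of the components of its normalization are $(i,g-i)$ with $2\leq i\leq g-2$, or $(h)$, or $(h,1)$. The first two loci have dimension $3g-6$, and are met only at generic points. The third has dimension $3g-5$. There are thus three kinds of surfaces to consider.

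\medskip\noindent\textbf{(1)} \textsl{The surface $C_1\times C_2$, obtained by moving the node joining two curves of genus at least two.} Here $-E=K_{C_1}+K_{C_2}$, which is ample.

\medskip\noindent\textbf{(2)} \textsl{The surface $C\times C$, obtained by gluing two points of a generic curve of genus $h$.} Let $\Delta$ be the diagonal, and let $K_1,K_2$ be the pullbacks of $K_C$. Then $-\delta_0=\psi_a+\psi_b=K_1+K_2+2\Delta$ and $\delta_1=\Delta$. Hence
\[-E=3(K_1+K_2)+2(K_1+K_2-\Delta).\]
As $h\geq 3$, the bundle $K_C$ is very ample, so $K_1+K_2-\Delta$ is globally generated. Thus $-E$ is ample.

\medskip\noindent\textbf{(3)} \textsl{The surface obtained by attaching an elliptic tail at a moving point.} Write $\lambda_1$ and $\lambda_h$ for the Hodge classes of the two factors of the coarse space $\overline{M}_{1,1}\times\overline{M}_h$. The generic hyperplanes cut out an integral curve $B_0\subset\overline{M}_{1,1}\times M_h$. Its function field $F$ is purely transcendental over that of $\M_h$. Its class is proportional to $(\lambda_1+\lambda_h)^{3h-3}$, so
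\[\lambda_h\cdot B_0=(3h-3)\,\lambda_1\cdot B_0>0 .\]
Let $B\to B_0$ be a finite cover by a regular curve carrying both families. Our surface is the total space $S\to B$ of the smooth family of genus $h$. Put $\psi=\omega_{S/B}$ and $\kappa=\psi^2=12\deg_B\lambda_h$. On $S$ we have $-\delta_1=\psi+\lambda_1$ and $\delta_0=12\lambda_1$. Therefore
\[-E=12L,\qquad L=\psi-4\lambda_1,\qquad 4\deg_B\lambda_1=\frac{\kappa}{9(h-1)} .\]

We apply the Nakai--Moishezon criterion. We have $L^2=\frac59\kappa>0$, and $L$ is positive on fibres. A horizontal curve determines a closed point of $C_F$, of separable degree $d$ say. Enlarge $B$ to a normal extension of $B_0$ over which its conjugates are distinct sections $P_1,\dots,P_d$. These have a common degree $x=\psi\cdot P_i=-P_i^2$.

Put $P=\sum P_i$ and $c=d/(2h-2)$. Then $P^2\geq-dx$, and $P-c\psi$ has degree zero on fibres. As in the classical argument of Arakelov and Szpiro, the Hodge index theorem gives
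\[0\geq(P-c\psi)^2\geq-dx-2cdx+c^2\kappa .\]
By Lemma \ref{Degree}, $c\geq\frac12$. So
\[x\geq\frac{c}{1+2c}\cdot\frac{\kappa}{2h-2}\geq\frac{\kappa}{8(h-1)}>\frac{\kappa}{9(h-1)} .\]
Hence $L\cdot P_i>0$, and $L$ is ample.
\end{proof}

\subsection{Proof of Proposition \ref{Lefschetz}}
This is a local Lefschetz theorem of a known type; compare \cite{SGA2, BdJ}. We include the short argument.

\begin{proof}
Let $\mathcal{A}_0$ be the sheaf of algebras of the cover. It lifts uniquely to a finite \'etale algebra $\mathcal{A}_s$ on the thickening of $U_0$ defined by $p^{s+1}$. Put
\[H^i=H^i\bigl(R\varprojlim_s R\Gamma(U_0,\mathcal{A}_s)\bigr).\]
These modules are derived $p$-complete, and there are exact sequences
\[0\to H^i/p\to H^i(U_0,\mathcal{A}_0)\to H^{i+1}[p]\to 0 .\]

The ring $R/p$ is equidimensional of dimension three, and $\mathcal{A}_0$ is locally free on the regular scheme $U_0$. By Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA2}, the modules $H^i(U_0,\mathcal{A}_0)$ are finitely generated for $i=0,1$. The one for $i=1$ is supported at $\mathfrak m$. By Nakayama's lemma for derived complete modules, $H^0$ and $H^1$ are finitely generated over $R$. Moreover $H^1/p$ is supported at $\mathfrak m$, and hence so is $H^1[p]$.

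Thus $H^0$ is a finite $R$-algebra without $p$-torsion, and $H^0/p$ restricts to $\mathcal{A}_0$ on $U_0$. By the local criterion for flatness, $H^0$ is \'etale over every point of $U_0$. It is therefore \'etale over an open neighbourhood of $U_0$.
\end{proof}

\end{document}
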